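\documentclass[12pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{korl}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Rm}{\mathrm{Rm}}

\title{Uniformly contractible manifolds of finite K-area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For every $n\geq 32$ we construct a uniformly contractible Riemannian metric of bounded geometry on $\R^n$ whose K-area is
  finite. The K-area remains finite if one admits bundles of Hilbert modules over arbitrary C*-algebras and products with
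  arbitrary manifolds. As an application, we obtain metrics on $S^n$ of bounded geometry and bounded K-area which are uniformly
  contractible up to arbitrarily large scales.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Almost flat bundles first appeared in the work of Connes, Gromov and Moscovici \cite{CGM} on the Novikov conjecture, and Gromov
\cite{G96} used them to measure the size of a Riemannian manifold. We use the terminology of Hunger \cite{Hu}. A Hermitian bundle
with compatible connection is \emph{$\epsilon$-flat} if its curvature satisfies
$\|\mathcal R^\nabla(X,Y)\|_{\mathrm{op}}\leq\epsilon\|X\wedge Y\|$. The \emph{K-area} of an oriented Riemannian manifold of even
dimension is the supremum of the numbers $1/\epsilon$ such that some $\epsilon$-flat bundle, with a parallel trivialization outside
a compact set, has a non-zero Chern number. In odd dimensions one first takes the product with $\R$. One may also admit bundles of
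finitely generated projective Hilbert modules over a C*-algebra $A$, as in \cite{HS,Ha,Hu}, and ask for a non-zero index in
$K_0(A)$. This makes it easier for the K-area to be infinite.

Infinite K-area is the hypothesis under which twisted Dirac operators obstruct uniformly positive scalar curvature. Among the
largeness properties which serve this purpose (see \cite{GL,G86,BH}) it is the weakest:
\[
  \text{hypereuclidean}\Rightarrow\text{hyperspherical}\Rightarrow\text{area-hyperspherical}\Rightarrow\text{infinite K-area}.
\]
Here an $n$-manifold is \emph{hyperspherical} (\emph{area-hyperspherical}) if it has maps to $S^n$ of non-zero degree which are
constant outside a compact set and contract lengths (areas) by arbitrarily large factors.

A closed manifold of infinite K-area is essential \cite{Ha,Hu}. The basic problem of the subject is the converse one, namely to
produce almost flat bundles from a topological kind of largeness. A complete Riemannian manifold is \emph{uniformly contractible}
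if there is a function $\rho$ such that every ball of radius $R$ is contractible in the concentric ball of radius $\rho(R)$. It has
\emph{bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded together with each of its
covariant derivatives. The universal cover of a closed aspherical manifold has both properties, and Gromov conjectured that these
two properties alone make a manifold large; see \cite{G86} and the list of conjectures in \cite{Dr1}. For manifolds which embed
coarsely into Hilbert space, versions of this were proved by Yu \cite{Yu} and Dranishnikov \cite{Dr2}. We show that even the
weakest form of the conjecture is false.

\begin{thm}\label{thm:main}
  For every $n\geq 32$ there are a complete Riemannian manifold $W$ and a number $\epsilon>0$ with the following properties.
  \begin{enumerate}
    \item[(a)] $W$ is diffeomorphic to $\R^n$, has bounded geometry, and is uniformly contractible.
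    \item[(b)] Let $Z$ be a manifold and $A$ a unital C*-algebra. Let $E,E'\to W\times Z$ be Hilbert $A$-module bundles with
      compatible connections which are $\epsilon$-flat on every slice $W\times\{z\}$. Let $\alpha\colon E\to E'$ be a
      connection-preserving isomorphism defined outside a compact set. Then there is an isomorphism $E\to E'$ over the whole of
      $W\times Z$ which agrees with $\alpha$ outside a possibly larger compact set.
  \end{enumerate}
  In particular, $W$ has finite K-area.
\end{thm}

\begin{korl}\label{korl:area}
  The manifold $W$ is not area-hyperspherical.
\end{korl}

There is also a version for closed manifolds.

\begin{korl}\label{korl:spheres}
  For $n\geq 32$ there are a function $\rho$, a number $\epsilon'>0$ and a sequence of metrics on $S^n$ of uniformly bounded
  geometry such that:
  \begin{itemize}
    \item for every $R$, all but finitely many of these metrics have the property that each $R$-ball is contractible in the
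      concentric $\rho(R)$-ball, and
    \item for each of these metrics, every $\epsilon'$-flat Hilbert module bundle is trivial.
  \end{itemize}
\end{korl}

The first property forces the filling radii to tend to infinity \cite{G83}, while the second one bounds the K-areas.

The closest earlier results are the following. Dranishnikov, Ferry and Weinberger \cite{DFW} found a uniformly contractible
manifold without proper Lipschitz maps of degree one to Euclidean space. It does not have bounded geometry, and the obstruction is
a torsion phenomenon. Two recent preprints \cite{O1,O2} show that the reduced and the maximal coarse assembly map can fail to be
rationally injective for spaces of bounded geometry. These spaces are coarse disjoint unions of finite graphs. The additional
difficulty in theorem \ref{thm:main} is that a single large ball with ordinary geometry, located anywhere in $W$, would carry a
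non-trivial almost flat bundle. The obstruction must therefore be present near every point and at every scale, including those
parts of $W$ which were added in order to create it.

We do not decide whether the universal cover of a closed aspherical manifold can have finite K-area, since our construction is not
periodic. The bound $n\geq 32$ comes from general position and has not been optimized.

The proof starts from the observation behind the extension theorems of Mishchenko and Teleman \cite{MT} and Hunger \cite{Hu}: an
almost flat bundle is determined by its parallel transport in a 2-skeleton. Hence every compactly supported almost flat bundle on
$W$ would be trivial if we could move the 2-skeleton of $W$ to infinity through uniformly Lipschitz maps. This is impossible,
because in a uniformly contractible manifold such a deformation would extend to all skeleta and kill the fundamental class. We move
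the 2-skeleton in a many-valued way instead. A point is replaced by a large finite cover of a fixed manifold whose fundamental
group has property (T), and the fibre of the bundle is replaced by the almost parallel sections over this cover. The covers are
assembled into a Seifert fibration over the 2-skeleton, with cone points in every triangle. Almost flat bundles do not notice the
cone points, but the cone points prevent the deformation from extending over the 3-cells.

The use of Kazhdan projections as an obstruction goes back to Higson, Lafforgue and Skandalis \cite{HLS}, and the persistence of
the spectral gap for almost representations is due to Manuilov and You \cite{MY}; see also \cite[Theorem 7.10]{DV}. The way in
which our Seifert fibrations wind around each other inside $W$ imitates the solenoids of Smale and Williams \cite{Wi}.

The paper is organized as follows. In section \ref{sec:probes} we study almost parallel sections over finite covers. The main point
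is proposition \ref{prop:probes}, according to which passing to a larger cover creates no new sections.

Section \ref{sec:seifert} introduces the Seifert fibrations and shows that they are contractible at any given scale once the covers
are deep enough.

In section \ref{sec:construction} we define $W$ as a cone over a sphere whose metric expands everywhere except along these
fibrations. The tool for this is the \emph{inflation lemma} \ref{lem:inflation}.

Part (a) of theorem \ref{thm:main} is proved in section \ref{sec:contractibility}. Part (b) and the corollaries follow in section
\ref{sec:karea}. The proofs of the inflation lemma and of an algebraic lemma are given in two appendices.

\section{Almost flat bundles and property (T)}

\label{sec:probes}

\subsection{A lattice and its spectral gap}

Choose a central division algebra of degree $3$ over $\Q$ and a maximal order in it. Let $\Gamma$ be the group of those elements of
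the order which have reduced norm $1$ and are congruent to $1$ modulo $3$. We use the following classical facts \cite{PR,BHV}. The
group $\Gamma$ is a torsion-free cocompact lattice in $\SL_3(\R)$, and hence has property (T). For all but finitely many primes
$p$ the order becomes isomorphic to $M_3(\Z_p)$, and by strong approximation $\Gamma$ is a dense subgroup of $\SL_3(\Z_p)$. Since
non-zero elements of a division algebra have non-zero reduced norm,
\begin{equation}\label{eq:det}
  \det(\gamma-1)\neq 0\qquad\text{for all }\gamma\in\Gamma-\{1\}.
\end{equation}
Put $X=\SL_3(\R)/\mathrm{SO}(3)$ and $F=\Gamma\backslash X$. We fix a smooth triangulation of the closed $5$-manifold $F$ and lift
it to all covers of $F$.

Let $\Phi$ be a finite cover of $F$. An \emph{$\epsilon$-flat cocycle} on $\Phi$ consists of Hilbert $A$-modules $V_z$, one for
each vertex, and unitaries $\tau_{zz'}=\tau_{z'z}^*\colon V_{z'}\to V_z$ for adjacent vertices, such that the product around every
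triangle is $\epsilon$-close to the identity. Its Laplacian is the positive operator
\[
  (\Delta s)(z)=\sum_{z'\sim z}\bigl(s(z)-\tau_{zz'}s(z')\bigr)\qquad\text{on }\bigoplus_zV_z.
\]

\begin{lem}[cf.\ \cite{MY}]\label{lem:gap}
  There are $\kappa,\epsilon_0>0$, independent of $\Phi$ and $A$, such that the spectrum of $\Delta$ is disjoint from
  $[\kappa,2\kappa]$ for every $\epsilon_0$-flat cocycle, and disjoint from $(0,2\kappa]$ for every $0$-flat cocycle.
\end{lem}
\begin{proof}
  Taking direct sums over the fibres of $\Phi\to F$, we may assume that $\Phi=F$. After identifying the modules along a maximal
  tree, the $\tau_{zz'}$ are unitaries in a C*-algebra $B$, and $\Delta$ is a matrix over $B$ of fixed size.

  A $0$-flat cocycle is a homomorphism $\Gamma\to U(B)$. Represent $B$ faithfully on a Hilbert space. On the $\Gamma$-invariant
  vectors, $\Delta$ is the ordinary Laplacian of a fixed finite graph. On their orthogonal complement, $\Delta$ has a positive
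  lower bound depending only on $F$. Indeed, if $\|s\|=1$ and $\langle\Delta s,s\rangle$ is small, then the components of $s$ are
  almost equal and almost invariant under a fixed generating set, which property (T) excludes. This gives $\kappa$.

  If there were no $\epsilon_0$, we would find $\frac 1i$-flat cocycles over algebras $B_i$ with spectral values converging to
  some $\lambda\in[\kappa,2\kappa]$. They define a $0$-flat cocycle over $\prod B_i/\bigoplus B_i$ with $\lambda$ in its spectrum,
  which is a contradiction.
\end{proof}

\subsection{Probes}

Let $W$ be any uniformly contractible manifold of bounded geometry, and let $E\to W$ be an $\epsilon$-flat Hilbert $A$-module
bundle. Choose a minimizing geodesic for every unordered pair of points of $W$, and denote parallel transport along it by
$\tau_{ww'}\colon E_{w'}\to E_w$.

A loop of length at most $R$ bounds a disk whose area is bounded in terms of $R$. To see this, push a null-homotopy of bounded
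diameter into the 2-complex spanned by a fine net, where only finitely many combinatorial configurations can occur. The holonomy
around a disk differs from the identity by at most $\epsilon$ times its area \cite[section 2]{Hu}. Therefore
\begin{equation}\label{eq:holonomy}
  \|\tau_{ww'}\tau_{w'w''}-\tau_{ww''}\|\leq c(R)\epsilon\qquad\text{if }\{w,w',w''\}\text{ has diameter at most }R.
\end{equation}
We fix a number $D>0$. In this section, $O(\epsilon)$ denotes an operator whose norm is at most $\epsilon$ times a constant
depending only on $W$ and $D$, and we assume that $\epsilon$ is small in terms of $W$ and $D$.

\begin{dfn}
  A \emph{probe} $(\Phi,\phi)$ consists of a connected finite cover $\Phi$ of $F$ and a map $\phi$ from the vertices of $\Phi$ to
  $W$ which sends adjacent vertices to points at distance at most $D$. A \emph{morphism} $(\Phi,\phi)\to(\Phi',\phi')$ is a
  covering map $c\colon\Phi\to\Phi'$ over $F$ such that $d(\phi(z),\phi'(cz))\leq D$ for all vertices $z$. A probe is
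  \emph{rooted} if a finite chain of morphisms leads from it to a probe whose map is constant.
\end{dfn}

By \eqref{eq:holonomy}, the bundle $E$ induces an $\epsilon_0$-flat cocycle on every probe. We equip
$\ell^2(\Phi,\phi)=\bigoplus_zE_{\phi(z)}$ with the inner product given by averaging over the vertices. Let $P_\phi$ be the
spectral projection of the Laplacian $\Delta_\phi$ for the interval $[0,\kappa)$. Its image $V(\Phi,\phi)$ is a finitely generated
projective Hilbert $A$-module, the module of \emph{almost parallel sections}. If $\phi$ is constant with value $w$, then
$V(\Phi,\phi)\cong E_w$ consists of the constant sections, by lemma \ref{lem:gap} and the connectedness of $\Phi$.

A morphism $c$ induces an isometry
\[
  U_c\colon\ell^2(\Phi',\phi')\to\ell^2(\Phi,\phi),\quad (U_cs)(z)=\tau_{\phi(z)\phi'(cz)}\,s(cz),
\]
and we put $T_c=P_\phi U_c\colon V(\Phi',\phi')\to V(\Phi,\phi)$.

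\begin{prop}\label{prop:probes}
  If $c$ is a morphism whose target is rooted, then $T_c^*T_c=\id+O(\epsilon)$ and $T_cT_c^*=\id+O(\epsilon)$. If $c$, $c'$ and
  $c'c$ are morphisms, then $T_cT_{c'}=T_{c'c}+O(\epsilon)$.
\end{prop}
\begin{proof}
  A covering map is bijective on the neighbours of each vertex. Thus \eqref{eq:holonomy} gives
  $\Delta_\phi U_c=U_c\Delta_{\phi'}+O(\epsilon)$ and $U_cU_{c'}=U_{c'c}+O(\epsilon)$. By lemma \ref{lem:gap} and the Cauchy
  integral formula,
  \begin{equation}\label{eq:intertwine}
    P_\phi U_c=U_cP_{\phi'}+O(\epsilon).
  \end{equation}
  This proves the first and the last formula. It also proves the second one if $c$ is the identity of $\Phi$, since $U_c$ is then
  unitary. As $c$ factors through the probe $(\Phi,\phi'c)$, it remains to treat the case $\phi=\phi'c$. In this case $U_c$ is the
  pullback, it intertwines the Laplacians exactly, and we have to show that every element of $V(\Phi,\phi'c)$ is a pullback.

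  Since the target is rooted, there are probes $(\Phi',\phi'_i)$, $0\leq i\leq l$, such that $\phi'_0=\phi'$, the map $\phi'_l$ is
  constant, and consecutive maps have distance at most $D$. Each $\ell^2(\Phi,\phi'_ic)$ is the orthogonal sum of the pullbacks and
  the sections whose sum over every fibre of $c$ vanishes, and the Laplacian respects this decomposition. Let $P_i^\perp$ be the
  part of $P_{\phi'_ic}$ in the second summand. The unitary $\ell^2(\Phi,\phi'_{i+1}c)\to\ell^2(\Phi,\phi'_ic)$ induced by the
  identity of $\Phi$ respects the decompositions as well. By \eqref{eq:intertwine}, it conjugates $P_{i+1}^\perp$ to a projection
  at distance less than $1$ from $P_i^\perp$. Hence $P_{i+1}^\perp=0$ implies $P_i^\perp=0$. Now $P_l^\perp=0$ because constant
  sections are pullbacks, so $P_0^\perp=0$.
\end{proof}

It will be essential that these estimates depend neither on the degrees of the covers nor on the length $l$ of the chain.

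\section{Seifert fibrations over 2-complexes}

\label{sec:seifert}

From now on, simplicial complexes carry the path metric which on each simplex is half the $\ell^1$-distance of the barycentric
coordinates. Then simplicial maps are $1$-Lipschitz, and disjoint subcomplexes have distance at least $1$. The \emph{degree} of a
complex is the maximal number of neighbours of a vertex. Throughout this section we fix an integer $d\geq 2$, and all constants
depend only on $d$.

\subsection{Cone points}

Take a wedge of $2d$ circles of length $1$, named by $2d$ letters. Consider the cyclic words $x^{\pm1}y^{\pm1}z^{\pm1}$ in three
different letters, up to inversion. Along each of them we attach a hyperbolic orbifold which is a disk with geodesic boundary of
length $3$ and with two cone points, of orders $2$ and $3$. Denote the result by $\OO$, its orbifold fundamental group by $H$, and
its universal orbifold cover by $\tilde\OO$. The space $\tilde\OO$ is glued from trees and convex subsets of the hyperbolic plane
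along geodesics, in a tree-like pattern. So it is CAT($-1$) \cite[chapter II.11]{BrH}, and $H$ acts on it properly and cocompactly.
The following lemma is proved in appendix \ref{app:linear}.

\begin{lem}\label{lem:linear}
  For infinitely many primes $p$ there is an embedding $H\subset\SL_3(\Z_p)$ such that $\det(h-1)=0$ for all $h\in H$.
\end{lem}

We fix such an embedding, for a prime $p$ such that $\Gamma$ is dense in $\SL_3(\Z_p)$. We also fix a triangulation of $\OO$ in
which the wedge point and the cone points are vertices and the circles are subcomplexes, and we subdivide it barycentrically.

Let $Y$ be a simplicial 2-complex of degree at most $d$. A \emph{labelling} of $Y$ assigns an orientation and one of the $2d$
letters to each edge, such that edges with a common vertex get different letters. A labelling of a subcomplex can always be
extended, since an edge meets at most $2d-2$ others. A labelling defines a locally injective map $Y\to\OO$, which identifies each
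open triangle with one of the open disks. Pulling back the triangulation of $\OO$ gives a subdivision $Y'$ of $Y$, in which every
subcomplex of $Y$ is full.

Put $\hat Y=Y\times_\OO\tilde\OO$. The group $H$ acts simplicially on $\hat Y$ with quotient $Y'$, and the stabilizers have order
at most $3$. The map $\hat Y\to\tilde\OO$ is a local isometry, because it is locally injective and the link of a point on one of
the circles is a graph all of whose edges have length $\pi$. By \cite[II.4.14]{BrH}, it identifies each component of $\hat Y$ with
a convex subset of $\tilde\OO$.

\subsection{The fibrations}

For $a\geq 1$ let $G_a=\SL_3(\Z/p^a)$ and $F_a=\Gamma\backslash(G_a\times X)$, where $\gamma(g,x)=(g\gamma^{-1},\gamma x)$. This is
a connected finite cover of $F$, and $H$ acts on it by deck transformations via left multiplication on $G_a$. Let $F_0$ be a point.
For a simplex $\sigma$ of $Y'$, let $\hat\sigma$ be the set of simplices of $\hat Y$ above $\sigma$, and put
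\[
  F_a(\sigma)=H\backslash(\hat\sigma\times F_a).
\]
Since $H$ is transitive on $\hat\sigma$, this is a connected finite cover of $F$ if $a\geq 1$, and a point if $a=0$. For
$\sigma'\subset\sigma$ and $a'\leq a$ there are canonical simplicial maps $F_a(\sigma)\to F_{a'}(\sigma')$. They are compatible
with composition, and they are covering maps over $F$ if $a'\geq 1$.

\begin{dfn}
  A \emph{level function} $a$ assigns a non-negative integer to every vertex of $Y'$, such that the values at adjacent vertices
  differ by at most $1$. Write $a(\sigma)$ for its maximum on $\sigma$. Consider the pairs $(\sigma,\zeta)$, where $\sigma$ is a
  simplex of $Y'$ and $\zeta$ is a simplex of $F_{a(\sigma)}(\sigma)$. Put $(\sigma',\zeta')\leq(\sigma,\zeta)$ if
  $\sigma'\subset\sigma$ and $\zeta'$ is a face of the image of $\zeta$. We define $\Theta(Y,a)$ to be the simplicial complex whose
  simplices are the chains in this partially ordered set.
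\end{dfn}

The dimension of $\Theta(Y,a)$ is at most $2+5=7$. Its degree is bounded by a constant $d'$, since the maps which enter the
definition of the order have fibres of bounded cardinality. There is a simplicial projection from $\Theta(Y,a)$ to the barycentric
subdivision of $Y'$. It is an isomorphism over every subcomplex on which $a$ vanishes, and we regard such a subcomplex as a subspace
of $\Theta(Y,a)$. If $a'\leq a$, there is a canonical simplicial map $\Theta(Y,a)\to\Theta(Y,a')$ over $Y$. The same is true for the
parts lying over any subcomplex of $Y'$ on which $a'\leq a$.

\begin{lem}\label{lem:unwrapping}
  For every $R$ there are $R'$ and $a_0$ such that for every labelled $Y$ and every constant level function $a\geq a_0$, each
  $R$-ball in $\Theta(Y,a)$ is contractible in the concentric $R'$-ball.
\end{lem}
\begin{proof}
  For constant $a\geq 1$, the complex $\Theta(Y,a)$ is the barycentric subdivision of the cell complex
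  $H\backslash(\hat Y\times F_a)$. (This cell complex is regular, because different faces of a cell have different images in
  $Y'\times F$.) As $\Gamma$ surjects onto $G_a$, we get
  \[
    \Theta(Y,a)=\Sigma_a\backslash(\hat Y\times X),\qquad\Sigma_a=\{(h,\gamma)\in H\times\Gamma:h\equiv\gamma\bmod p^a\}.
  \]
  Each component of $\hat Y\times X$ is convex in the CAT(0) space $\tilde\OO\times X$, and its simplicial metric is uniformly
  bi-Lipschitz equivalent to the CAT(0) metric. So its $R$-balls are contractible in $R'$-balls, and it suffices to show that for
  large $a$, no non-trivial element of $\Sigma_a$ moves a point by at most $3R$.

  The action of $H\times\Gamma$ on $\tilde\OO\times X$ is proper and cocompact. Hence such an element is conjugate to a member
  $(h,\gamma)\neq(1,1)$ of a finite set which depends only on $R$. Then $h$ and $\gamma$ are conjugate in $G_a$. If $\gamma=1$,
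  this says that $h\equiv 1\bmod p^a$ although $h\neq 1$. If $\gamma\neq 1$, it implies that
  $\det(\gamma-1)\equiv\det(h-1)=0\bmod p^a$, although $\det(\gamma-1)\neq 0$ by \eqref{eq:det}. Both are impossible for large $a$.
\end{proof}

\section{Construction of the manifold}

\label{sec:construction}

\subsection{The inflation lemma}

Let $m=n-1\geq 31$ and $S=S^m$. A \emph{framing} is an oriented trivialization $\xi\colon S\times\R^{m+1}\to TS\oplus\R$.

\begin{dfn}
  A Riemannian metric on $S$ is \emph{tame} if its sectional curvatures lie in $[-1,1]$, its injectivity radius is at least $1$, it
  has an orthonormal framing with $|\nabla\xi|\leq 1$, and $|\nabla^k\Rm|\leq c_k$ for all $k\geq 1$. Here the $c_k>0$ are the
  constants from lemma \ref{lem:smoothing}, which depend only on $m$.
\end{dfn}

For example, a round metric of large radius is tame. The next lemma expands a tame metric everywhere except along a given complex.
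Its proof is the content of appendix \ref{app:inflation}.

\begin{lem}[Inflation lemma]\label{lem:inflation}
  For every $d'$ there is $L\geq 1$, and for every $d'$ and $M$ there are constants $C_0,C_1,\ldots$, such that the following
  holds. Let $g$ be a tame metric, let $\Theta$ be a finite simplicial complex of dimension at most $7$ and degree at most $d'$,
  and let $u\colon\Theta\to(S,g)$ be an $M$-Lipschitz map which sends at most $M$ vertices into each unit ball. Then there are a
  tame metric $g'$, an embedding $f\colon\Theta\to S$, an open set $U\subset S$, and maps $r\colon U\to\Theta$ and
  $\pi\colon S\to S$ such that:
  \begin{enumerate}
    \item[(I1)] $C_0^{-1}g\leq g'\leq C_0g$, and $|\nabla_g^kg'|_g\leq C_k$ for $k\geq 1$.
    \item[(I2)] With respect to $g'$, the set $U$ contains the $1$-neighbourhood of $f(\Theta)$, and $f$ and $r$ are locally
      $L$-Lipschitz. Furthermore, $rf=\id$.
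    \item[(I3)] We have $\pi=ur$ on $U$, and $\pi\colon(S,g')\to(S,g)$ is $\frac 12$-Lipschitz near every point of $S-U$.
    \item[(I4)] There is a homotopy from $\id$ to $\pi$ which is $C_0$-Lipschitz with respect to $g$.
  \end{enumerate}
\end{lem}

The lemma can be iterated because $g'$ is again tame and $L$ does not depend on $M$.

\subsection{The recursion}

Choose $d_1\geq 3$ such that for every tame metric and every $\nu\leq\frac 1{20}$, a ball of radius $10\nu$ contains at most $d_1$
points of a $\nu$-separated set. We apply section \ref{sec:seifert} with $d=10d_1$ and obtain a degree bound $d'$. The remaining
constants are chosen in the following order: a sufficiently large $L$ for which lemma \ref{lem:inflation} holds, a small
$\nu<1/(20L)$, a large $M$, and finally the $C_k$. All of them depend only on $m$.

We will construct tame metrics $g_j$ and finite labelled 2-complexes $\emptyset=Y_0\subset Y_1\subset\cdots$ of degree at most $d$.
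For $j\geq 1$, the complex $Y_j$ has a \emph{top layer} $N_j$. This is a subcomplex disjoint from $Y_{j-1}$, and the new simplices
of $Y_{j+1}$ will meet $Y_j$ only in $N_j$. Put $Y=\bigcup Y_j$. For a vertex $v$ of $Y'$, let $\beta(v)$ be the least $j$ with
$v\in Y_j$. Then $j-\beta$ is a level function on $Y_j$, and we set
\[
  \Theta_j=\Theta(Y_j,j-\beta).
\]
Note that $N_j\subset\Theta_j$. Let $\Theta_j^s\subset\Theta_j$ be the part lying over $Y_{j-s}$, where all levels are at least
$s$. Lowering the levels by one defines simplicial maps $q\colon\Theta_{j+1}^1\to\Theta_j$ with
$q^{-1}(\Theta_j^s)=\Theta_{j+1}^{s+1}$. Along with $g_j$ and $Y_j$, we construct $f_j$, $U_j$ and $r_j$ which satisfy (I2) for
$\Theta_j$ and $g_j$.

Let $g_0$ be any tame metric, and suppose that stage $j$ is complete. By (I2), the images under $f_j$ of disjoint subcomplexes of
$\Theta_j$ have distance at least $1/L$.

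\emph{The new layer.} Choose a maximal $\nu$-separated subset of $(S,g_j)$. Let $N_{j+1}$ be the 2-complex whose simplices are its
subsets with at most three elements and diameter at most $10\nu$. If $j=0$, put $Y_1=N_1$. Otherwise we join $N_{j+1}$ to $Y_j$ as
follows.

For each vertex $y$ of $N_j$, choose a vertex $y^+$ of $N_{j+1}$ within distance $\nu$ of $f_j(y)$, and add a \emph{vertical edge}
$yy^+$. The vertices $y^+$ are distinct since $2\nu<1/L$. For each edge $e=yy'$ of $N_j$, choose an embedded edge path $e^+$ in
$N_{j+1}$ from $y^+$ to $y'^+$ whose vertices lie within distance $\nu$ of $f_j(e)$. Edges $e$ whose paths $e^+$ pass through a
common vertex intersect pairwise, so there are at most $d_1$ of them. Now $e$, $e^+$ and two vertical edges form an embedded cycle
$\partial_e$, and we attach a disk along it. This disk consists of a collar $\partial_e\times[0,1]$, in which each square is cut
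into two triangles, and an inner polygon, which is triangulated by a zigzag of diagonals. The result is $Y_{j+1}$. Each vertex of a
layer lies on at most two vertical edges and at most $2d_1$ disks, so the degree stays below $d$. We extend the labelling to
$Y_{j+1}$.

\emph{The map $u\colon\Theta_{j+1}\to(S,g_j)$.} On $\Theta_{j+1}^1$ let $u=f_jq$. Over the new simplices, $u$ will factor through
the projection to $Y_{j+1}$, as it already does over $N_j$. The simplices of $N_{j+1}$ are mapped to the geodesic simplices spanned
by their vertices, and $yy^+$ is mapped to the geodesic from $f_j(y)$ to $y^+$. This defines $u$ on each cycle $\partial_e$.

Choose a retraction $\mu\colon\partial_e\to e$ which is affine on edges, collapses the vertical edges, and satisfies
$d(f_j\mu(x),x)\leq\nu$ for the vertices $x$ of $e^+$. By (I2), it maps adjacent vertices of $e^+$ to points at distance at most
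$12L\nu$ in $\Theta_j$. Extend $\mu$ affinely over the triangles of the inner polygon, and put $u=f_j\mu$ there. On the collar,
interpolate between $u|_{\partial_e}$ and $f_j\mu$ along short geodesics. On the square $e\times[0,1]$ this interpolation is
stationary. On the other squares and on $N_{j+1}$, the Lipschitz constant of $u$ is at most $L^2\nu$ times a constant depending only
on $d$.

Let $\Theta_{j+1}^\sharp$ be the subcomplex lying over the inner polygons and the squares $e\times[0,1]$. If $L$ is large in terms
of $d$, and $\nu$ is small in terms of $L$, then:
\begin{enumerate}
  \item[(U1)] On $\Theta_{j+1}^1$ we have $u=f_jq$.
  \item[(U2)] On $\Theta_{j+1}^\sharp$, the map $u$ is the composition of $f_j$ with a map to $N_j\subset\Theta_j$ which is
    $L$-Lipschitz on each simplex.
  \item[(U3)] Near all other points, and in particular near $N_{j+1}$, the map $u$ is $1/(8L^2)$-Lipschitz.
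\end{enumerate}
The map $q$ sends a bounded number of vertices to each vertex, the images under $f_j$ of the vertices are $1/L$-separated, and the
lengths of the paths $e^+$ are bounded in terms of $L$ and $\nu$. So $u$ satisfies the hypotheses of lemma \ref{lem:inflation} for a
number $M$ which depends only on $m$, $L$ and $\nu$. The lemma provides $g_{j+1}$, $f_{j+1}$, $U_{j+1}$, $r_{j+1}$ and a map
\[
  \pi_j\colon(S,g_{j+1})\to(S,g_j).
\]
This completes the recursion.

\subsection{The manifold}

Let $\theta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and equal to $1$ near $1$. We give $S\times[0,\infty)$ the metric
which on $S\times[j,j+1]$ is
\[
  dt^2+(1-\theta(t-j))g_j+\theta(t-j)g_{j+1}.
\]
Then we glue an $n$-disk to $S\times\{0\}$ and extend the metric over it. This defines $W$. It is complete and diffeomorphic to
$\R^n$, and it has bounded geometry by (I1) and the tameness of the $g_j$. We call $t$ the \emph{height}, and we denote the disk of
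all points of height at most $j$ by $W_j$.

The \emph{position} of a vertex $x$ of $\Theta_j$ is the point $(f_j(x),j)\in W$. Adjacent vertices have positions at distance at
most $L$. Since $\pi_jf_{j+1}=u$, property (I4) shows that the position of a vertex $x$ of $\Theta_{j+1}$ has uniformly bounded
distance from $(u(x),j)$. If $x\in\Theta^1_{j+1}$, the latter point is the position of $q(x)$.

A vertex $v$ of $Y'$ has level $0$ in $\Theta_{\beta(v)}$, so it is a vertex of this complex. Let $b(v)\in W$ be its position. By
the preceding remarks, $b$ maps adjacent vertices to points at uniformly bounded distance, and for a vertex $x$ of $N_{j+1}$ the
point $b(x)$ has uniformly bounded distance from $(x,j)$.

\section{Uniform contractibility}

\label{sec:contractibility}

We contract a ball in $(S,g_j)$ by applying $\pi_{j-1},\pi_{j-2},\ldots$ in turn. After a bounded number of steps, either the ball
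has become very small, or it lies in a part of some $\Theta_i$ where lemma \ref{lem:unwrapping} applies.

\subsection{A weighted length}

The speed of a Lipschitz path in a metric space exists almost everywhere, and the speeds of two such paths agree almost everywhere
on the set where the paths agree. All inequalities between speeds are meant to hold almost everywhere. For a Lipschitz path $\gamma$
in $S$, we define the \emph{weighted speed}
\[
  w_j(\gamma)=\begin{cases}
    |(r_j\gamma)'|/(2L)&\text{where }\gamma\in f_j(N_j),\\
    |(r_j\gamma)'|&\text{where }\gamma\in f_j(\Theta_j-N_j),\\
    2L|\gamma'|_{g_j}&\text{elsewhere.}
  \end{cases}
\]
Its integral is the \emph{weighted length}. By (I2),
\begin{equation}\label{eq:weights}
  \frac{|\gamma'|_{g_j}}{2L^2}\leq w_j(\gamma)\leq 2L|\gamma'|_{g_j},\qquad\text{and}\qquad
  |(r_j\gamma)'|\leq 2Lw_j(\gamma)\quad\text{where }\gamma\in U_j.
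\end{equation}

\begin{lem}\label{lem:weights}
  We have $w_j(\pi_j\gamma)\leq w_{j+1}(\gamma)$. Where $\gamma\notin f_{j+1}(\Theta_{j+1}^1)$, we have
  $w_j(\pi_j\gamma)\leq\frac 12w_{j+1}(\gamma)$.
\end{lem}
\begin{proof}
  Where $\gamma\notin U_{j+1}$, property (I3) gives $w_j(\pi_j\gamma)\leq L|\gamma'|_{g_{j+1}}=\frac 12w_{j+1}(\gamma)$. Elsewhere
  $\pi_j\gamma=u\eta$ with $\eta=r_{j+1}\gamma$, and there are three cases.

  Where $\eta\in\Theta^1_{j+1}$, we have $w_j(\pi_j\gamma)\leq|\eta'|$ by (U1). This equals $w_{j+1}(\gamma)$ if $\gamma$ lies in
  the image of $f_{j+1}$, and is at most $L|\gamma'|_{g_{j+1}}=\frac 12w_{j+1}(\gamma)$ otherwise. Where
  $\eta\in\Theta^\sharp_{j+1}$, property (U2) gives $w_j(\pi_j\gamma)\leq\frac 12|\eta'|$, and $|\eta'|\leq w_{j+1}(\gamma)$
  because $\eta\notin N_{j+1}$. In the remaining case, (U3) and \eqref{eq:weights} give
  $w_j(\pi_j\gamma)\leq|\eta'|/(4L)\leq\frac 12w_{j+1}(\gamma)$.
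\end{proof}

In particular, all compositions $\pi_i\cdots\pi_{j-1}\colon(S,g_j)\to(S,g_i)$ are $4L^3$-Lipschitz.

\subsection{Contraction of balls}

\begin{lem}\label{lem:old}
  For every $R$ there are integers $s$ and $R'$ such that the following holds. If $B\subset\Theta_j$ is an $R$-ball whose centre
  lies in $\Theta_j^{2s}$, then $B\subset\Theta_j^s$, and $q^s\colon B\to\Theta_{j-s}$ is null-homotopic in an $R'$-ball.
\end{lem}
\begin{proof}
  Take integers $R'\geq R$ and $a_0$ as in lemma \ref{lem:unwrapping}, and put $s=2R'+4+a_0$. The centre of $B$ lies over a simplex
  of $Y'$ which has a vertex of level $a_1\geq 2s$. Put $a=a_1-R'-2\geq s$. On the simplices of $Y_j'$ within distance $R'$ of the
  projection of the centre, all levels lie between $a$ and $a+s$. Therefore $B\subset\Theta_j^s$, and $q^s|_B$ is the composition
  of a map from $B$ to an $R$-ball in $\Theta(Y_j,a)$, the inclusion into the concentric $R'$-ball, and a map from this ball to
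  $\Theta_{j-s}$. Both of these maps lower levels, so they do not increase lengths. The inclusion is null-homotopic by lemma
  \ref{lem:unwrapping}.
\end{proof}

\begin{prop}\label{prop:spheres}
  For every $R$ there are $T$ and $\rho$ such that for $j\geq T$, every $R$-ball in $(S,g_j)$ is contractible in the concentric
  $\rho$-ball.
\end{prop}
\begin{proof}
  Let $B$ be such a ball, put $\delta=1/(100L^2)$, and write $\Pi_i=\pi_i\cdots\pi_{j-1}$. Choose a $\delta/(2L)$-dense subset of
  $B$, and join its points to the centre by minimizing geodesics $\gamma_1,\ldots,\gamma_k$. Since $g_j$ is tame, we can bound $k$
  in terms of $R$. Every point of $B$ is joined to the centre by some $\gamma_l$ followed by a path of weighted length at most
  $\delta$. By lemma \ref{lem:weights}, this bound persists after applying any $\Pi_i$.

  Let $\ell_i$ be the sum of the weighted lengths of the paths $\Pi_i\gamma_l$. Then $0\leq\ell_{i-1}\leq\ell_i\leq 2LRk$. Let $s$
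  be given by lemma \ref{lem:old} for the radius $R_1=4L(2LR+1)$, and let $T$ be an upper bound for $2s\lceil 2LRk/\delta\rceil$.
  By the pigeonhole principle there is an index $i$ with $j-T\leq i-2s<i\leq j$ and
  \begin{equation}\label{eq:window}
    \ell_i-\ell_{i-2s}\leq\delta.
  \end{equation}

  Suppose first that none of the paths $\Pi_i\gamma_l$ meets $f_i(\Theta_i^{2s})$. Then, for every parameter value, the second
  inequality of lemma \ref{lem:weights} applies in at least one of the next $2s$ steps. Thus $\ell_{i-2s}\leq\frac 12\ell_i$, and
  $\ell_i\leq 2\delta$ by \eqref{eq:window}. It follows from \eqref{eq:weights} that $\Pi_i(B)$ lies in a $g_i$-ball of radius
  $6L^2\delta<1$, which is contractible.

  Now suppose that one of these paths contains a point $f_i(x)$ with $x\in\Theta_i^{2s}$. By lemma \ref{lem:weights} and
  \eqref{eq:window}, the parts of the $\Pi_i\gamma_l$ outside $f_i(\Theta_i)$ have total weighted length at most $2\delta$. So every
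  point of $\Pi_i(B)$ is joined to $f_i(x)$ by a path of weighted length at most $4LR+\delta$ whose part outside $f_i(\Theta_i)$
  has $g_i$-length at most $10L^2\delta<1$. Such a path stays in $U_i$. By \eqref{eq:weights}, the set $r_i\Pi_i(B)$ lies in the
  $R_1$-ball around $x$. Lemma \ref{lem:old} now shows that
  \[
    \Pi_{i-s}|_B=f_{i-s}\,q^s\,r_i\,\Pi_i|_B
  \]
  is null-homotopic in a set of bounded $g_{i-s}$-diameter.

  In both cases, some $\Pi_{i'}|_B$ with $i'\geq j-T$ is null-homotopic in a set of bounded $g_{i'}$-diameter. By (I4), the map
  $\Pi_{i'}$ is homotopic to the identity through tracks of bounded length, and by (I1) the metrics $g_{j-T},\ldots,g_j$ are
  comparable. All these bounds depend only on $R$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}(a)]
  Only uniform contractibility remains to be shown. An $R$-ball whose centre has height $t\geq R+1$ can be deformed vertically
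  into $S\times\{j\}$, where $j=\lfloor t\rfloor$. By (I1), its image lies in a $g_j$-ball whose radius is bounded in terms of $R$.
  If $t$ is large in terms of $R$, we apply proposition \ref{prop:spheres}. All other $R$-balls lie in a single disk $W_i$, where
  $i$ depends only on $R$.
\end{proof}

We will also need that $Y$ can serve as a 2-skeleton of $W$.

\begin{lem}\label{lem:skeleton}
  Every point of $W$ has uniformly bounded distance from some $b(v)$. For every $R$ there is $R'$ such that:
  \begin{enumerate}
    \item vertices $v,v'$ of $Y'$ with $d(b(v),b(v'))\leq R$ have distance at most $R'$ in $Y'$, and
    \item every edge loop of length at most $R$ in $Y$ can be contracted using at most $R'$ triangles.
  \end{enumerate}
\end{lem}
\begin{proof}
  The first assertion holds because the vertices of $N_{j+1}$ are $\nu$-dense in $(S,g_j)$. For (1), we move $v$ and $v'$ by a
  bounded distance, first into layers and then upwards along vertical edges, until they lie in the same layer $N_{j+1}$. Then they
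  have bounded $g_j$-distance by (I1), and hence bounded distance in $N_{j+1}$.

  For (2), we first push the loop off the interiors of the attached disks. If it meets several layers, we push each edge $e$ in the
  lowest one across its disk and cancel vertical edges. After a bounded number of such steps, we have a loop of bounded length in a
  single layer $N_{j+1}$. It determines a geodesic polygon in $(S,g_j)$. Any null-homotopy of this polygon gives a null-homotopy
  in $N_{j+1}$: triangulate it finely and move the vertices to nearest points of the net. For large $j$, proposition
  \ref{prop:spheres} thus gives a null-homotopy of bounded diameter. For the remaining $j$ there are only finitely many loops, and
  they are null-homotopic because $S$ is simply connected. Since $Y$ has bounded degree, a bound on the diameter leaves only
  finitely many combinatorial possibilities, so it yields a bound on the number of triangles.
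\end{proof}

\section{Finiteness of the K-area}

\label{sec:karea}

\subsection{A family of probes}

For a simplex $\sigma$ of $Y'$ and an integer $J\geq 0$ we define a probe $[\sigma,J]$ in $W$. Choose a vertex $v_\sigma$ of
$\sigma$ at which $\beta$ is minimal, and put $a=J-\beta(v_\sigma)$. If $a\geq 1$, then $\sigma$ lies in $Y_J$ and has level $a$ in
$\Theta_J$. In this case $[\sigma,J]$ consists of the cover $F_a(\sigma)$ and the map which sends a vertex $z$ to the position of
the vertex $(\sigma,z)$ of $\Theta_J$. If $a\leq 0$, then $[\sigma,J]$ consists of $F$ and the constant map with value
$b(v_\sigma)$.

\begin{lem}\label{lem:family}
  There is a number $D$ for which all $[\sigma,J]$ are probes, and for which the canonical covering maps are morphisms
  $[\sigma,J]\to[\sigma',J']$ whenever $\sigma'\subset\sigma$ and $J'\in\{J,J-1\}$, $J'\geq 0$. All these probes are rooted, and
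  $[\sigma,J]$ lies at height $\max(J,\beta(v_\sigma))$.
\end{lem}
\begin{proof}
  Adjacent vertices of $F_a(\sigma)$ give vertices of $\Theta_J$ at distance at most $2$. If the target of the covering map is of
  the first kind, the map is given by moving along at most one edge of $\Theta_J$ and applying $q$ at most once. Both operations
  change positions by a bounded amount. If the target is of the second kind, then $a\leq 2$. For $a\geq 1$, at most one edge of
  $\Theta_J$ and $a$ applications of $q$ lead from $(\sigma,z)$ to $v_\sigma$. So the whole probe $[\sigma,J]$ has bounded distance
  from $b(v_\sigma)$, and hence from $b(v_{\sigma'})$. Finally, the chain $[\sigma,J]\to[\sigma,J-1]\to\cdots\to[\sigma,0]$ ends in
  a constant probe.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of theorem \ref{thm:main}(b)]
  We first assume that $Z$ is a point. All constants in this proof depend only on $W$ and the data from which it was built. We are
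  going to extend $E$ to a bundle $\mathcal E$ over $W\times[0,\infty)$ in such a way that $\mathcal E$ near infinity depends only
  on $E$ near infinity.

  The pairs $(\sigma,J)$ are the vertices of the standard product triangulation of $Y\times[0,\infty)$ obtained from the
  barycentric subdivision of $Y'$. Its edges correspond to the morphisms of lemma \ref{lem:family}, and its triangles to
  commutative triangles of such morphisms. We attach the module $V[\sigma,J]$ of almost parallel sections to the vertex
  $(\sigma,J)$. Transport along an edge is defined to be $T_c$ in one direction and $T_c^*$ in the other. By proposition
  \ref{prop:probes}, transport around a triangle, or back and forth along an edge, is $\id+O(\epsilon)$. By lemma
  \ref{lem:skeleton}(2), the same holds for all edge loops of bounded length.

  Cover $W$ with bounded multiplicity by small convex balls with centres $w_l$, and choose subordinate continuous functions
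  $\psi_l\geq 0$ with $\sum\psi_l^2=1$. Choose vertices $v_l$ of $Y'$ such that $b(v_l)$ has bounded distance from $w_l$. Choose
  continuous functions $\theta_J\geq 0$ on $[0,\infty)$, supported in $(J-1,J+1)$, with $\sum\theta_J^2=1$. For $i=(l,J)$ put
  \[
    V_i=V[v_l,J],\qquad\chi_i(w,t)=\psi_l(w)\theta_J(t).
  \]
  If the supports of $\chi_i$ and $\chi_{i'}$ meet, lemma \ref{lem:skeleton}(1) provides an edge path of bounded length between the
  corresponding vertices. We take it in $Y\times\{0\}$ if both vertices lie there. Let $T_{ii'}\colon V_{i'}\to V_i$ be the
  transport along this path, where we arrange that $T_{ii}=\id$ and $T_{i'i}=T_{ii'}^*$. Then $T_{ii'}T_{i'i''}=T_{ii''}+O(\epsilon)$
  whenever the three supports have a common point. Hence the self-adjoint matrix
  \[
    Q(w,t)=\bigl(\chi_i(w,t)\chi_{i'}(w,t)T_{ii'}\bigr)_{i,i'},
  \]
  which has a bounded number of non-zero entries, satisfies $Q^2=Q+O(\epsilon)$. For small $\epsilon$, its spectral projection for
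  $(\frac 12,\infty)$ depends continuously on $(w,t)$. Let $\mathcal E$ be the bundle formed by the images of these projections.

  The probes with $J=0$ are constant. So $V_{(l,0)}=E_{b(v_l)}$, and transport in $Y\times\{0\}$ is parallel transport in $E$. By
  \eqref{eq:holonomy}, the range projection of the isometry
  \[
    E_w\to\bigoplus_lV_{(l,0)},\qquad x\mapsto\bigl(\psi_l(w)\,\tau_{b(v_l)w_l}\tau_{w_lw}\,x\bigr)_l
  \]
  is $Q(w,0)+O(\epsilon)$. Composing this isometry with the spectral projection and taking the polar part, we obtain an isomorphism
  $E\cong\mathcal E|_{W\times\{0\}}$.

  We construct $\mathcal E'$ from $E'$ in the same way, with the same choices. By lemma \ref{lem:family}, the construction at
  $(w,t)$ uses parallel transport only along paths whose height is, up to a bounded error, at least $t$ and at least the height of
  $w$. Therefore $\alpha$ induces an isomorphism $\mathcal E\to\mathcal E'$ outside a compact set $K\subset W\times[0,\infty)$,
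  and for $t=0$ this isomorphism corresponds to $\alpha$. Choose a compactly supported continuous function
  $\lambda\colon W\to[0,\infty)$ whose graph misses $K$. By homotopy invariance of bundles, the restrictions of $\mathcal E$ to
  $W\times\{0\}$ and to the graph of $\lambda$ are isomorphic, by an isomorphism which is the identity outside a compact set. The
  same holds for $\mathcal E'$. The composition
  \[
    E\cong\mathcal E|_{\mathrm{graph}(\lambda)}\cong\mathcal E'|_{\mathrm{graph}(\lambda)}\cong E'
  \]
  agrees with $\alpha$ outside a compact set.

  For general $Z$, we perform the construction on every slice. It depends continuously on $z$, so it gives bundles over
  $W\times Z\times[0,\infty)$. For $z$ outside a compact set, $\alpha$ is defined on the whole slice. Hence these bundles are again
  identified outside a compact set, and we conclude as before.
\end{proof}

\subsection{Proofs of the corollaries}

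\begin{proof}[Proof of corollary \ref{korl:area}]
  Let $f\colon W\to S^n$ be smooth and constant outside a compact set. If $n$ is even, pull back a fixed bundle with connection on
  $S^n$ whose top Chern class is non-zero. If $f$ contracts areas strongly enough, the pullback is $\epsilon$-flat. By theorem
  \ref{thm:main} its top Chern number vanishes, so $\deg f=0$. If $n$ is odd, take the product of $f$ with a compactly supported
  map $\R\to S^1$ of degree one. Compose it with a fixed smooth map $S^n\times S^1\to S^{n+1}$ of degree one which collapses
  $S^n\vee S^1$, and argue in the same way with $Z=\R$.
\end{proof}

\begin{proof}[Proof of corollary \ref{korl:spheres}]
  The metric of $W$ is a product near $S\times\{j\}$. So the double of $W_j$ is a smooth Riemannian $n$-sphere, and these doubles
  have uniformly bounded geometry. The first property follows from proposition \ref{prop:spheres}, exactly as in the proof of
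  theorem \ref{thm:main}(a).

  For $i\geq j$, map $S\times[i,i+1]$ to $S\times\{j\}$ by the homotopy from $\id$ to $\pi_i$, followed by $\pi_j\cdots\pi_{i-1}$.
  These maps fit together to a retraction $W\to W_j$, whose Lipschitz constant is independent of $j$ by lemma \ref{lem:weights}.
  After smoothing, it gives two uniformly Lipschitz smooth maps $G_\pm$ from $W$ onto the two halves of the double. They agree on
  $S\times[j,\infty)$, and map each $S\times\{t\}$, $t\geq j$, to the equator by a homotopy equivalence.

  Let $E$ be an $\epsilon'$-flat bundle on the double. If $\epsilon'$ is small, the bundles $G_\pm^*E$ are $\epsilon$-flat, and they
  coincide outside $W_j$. By theorem \ref{thm:main}, their identification over $S\times\{t\}$ extends over the disk bounded by this
  sphere if $t$ is large. This means that the clutching function of $E$ is null-homotopic, so $E$ is trivial.
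\end{proof}

\appendix

\section{Proof of the inflation lemma}

\label{app:inflation}

We begin with a standard smoothing statement, which also defines the constants $c_k$.

\begin{lem}\label{lem:smoothing}
  The constants $c_k$ can be chosen such that for every $K$ there is $\Lambda$ with the following property. Let $h$ be a metric on
  $S$ with $|\mathrm{sec}|\leq K$, whose unit balls have volume at least $1/K$, and which has an orthonormal framing with
  $|\nabla\xi|\leq K$. Then there is a tame metric $g'$ with $\Lambda^{-1}h\leq g'\leq\Lambda h$. The derivatives $\nabla_h^kg'$
  are bounded in terms of $K$ and of bounds for the covariant derivatives of the curvature of $h$.
\end{lem}
\begin{proof}
  Bounds on curvature and volume give a lower bound on the injectivity radius \cite{CGT}. After rescaling by a factor depending on
  $K$, we may thus assume that $|\mathrm{sec}|\leq 1$, that $|\nabla\xi|\leq 1$, and that the injectivity radius is at least $1$. By
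  \cite{Shi}, the Ricci flow $h(t)$ exists up to a time $t_0=t_0(m)$, stays within a factor $2$ of $h$, and satisfies
  $|\nabla^k\Rm|\leq c_k't^{-k/2}$ with $c'_k=c_k'(m)$. Since $t^{-1/2}$ is integrable, the difference of the Levi-Civita
  connections of $h(t_0)$ and $h$ is bounded in terms of $m$. The same is then true for the covariant derivative of the
  orthonormalized framing, and \cite{CGT} bounds the injectivity radius of $h(t_0)$ from below. Hence a multiple of $h(t_0)$ by a
  large factor depending only on $m$ is tame, if we put $c_k=c'_kt_0^{-k/2}$. Initial bounds on the derivatives of the curvature
  persist along the flow, and integrating the flow equation gives the last assertion.
\end{proof}

In the proof of lemma \ref{lem:inflation}, a constant is \emph{universal} if it depends only on $m$ and $d'$. A quantity is
\emph{bounded} if it has a bound which may also depend on $M$. A smooth map is called bounded if each of its derivatives is, and a
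\emph{bounded homotopy} is one with bounded Lipschitz constant. Since $g$ is tame, normal coordinates have bounded transition maps.
So maps with bounded Lipschitz constant can be approximated, to any fixed accuracy, by bounded smooth maps.

\subsection{A flat model}

Colour the vertices of $\Theta$ with $d'^2+1$ colours, such that vertices at distance $1$ or $2$ have different colours. Assign
points of $\R^{15}$ in general position to the colours, and let $\jmath\colon\Theta\to\R^{15}$ be the resulting map which is affine
on simplices. It is injective on stars, and only finitely many configurations occur. So it is universally bi-Lipschitz on balls of
some universal radius $3\rho'$. For a small universal $\rho$ put
\[
  T'=\{(x,v)\in\Theta\times\R^{15}:|v-\jmath(x)|<5\rho\}/\sim,
\]
where $(x,v)\sim(x',v)$ if $d(x,x')<\rho'$. This is an equivalence relation if $\rho$ is small enough. The space $T'$ is a flat
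manifold containing $\Theta$, and $(x,v)\mapsto v$ extends $\jmath$ to a local isometry $T'\to\R^{15}$ with bounded image.

Extend the barycentric coordinates of $\Theta$ to universally Lipschitz functions $b_v\geq 0$ on $T'$, supported near the
respective stars. Let $t(x)\geq 0$ be the least number such that $\{v:b_v(x)>t(x)\}$ is a simplex or empty. Then $t$ is Lipschitz and
vanishes on $\Theta$. If $\rho$ is small, normalizing the vector $(\max(b_v-t,0))_v$ defines a retraction $r\colon T'\to\Theta$
with universal local Lipschitz constant.

Let $T=T'\times I$, where $I=(-5\rho,5\rho)^{m-15}$, with its flat metric $g_T$ and its standard parallelization. We extend $r$ to
$T$ by projecting to $T'$. Denote the open $s\rho$-neighbourhoods of $\Theta$ in $T'$ and $T$ by $T'_s$ and $T_s$.

\subsection{Embedding the model}

\begin{lem}\label{lem:embedding}
  There is a bounded smooth embedding $\iota\colon T_3\to S$ with bounded inverse differential, such that $\iota$ is boundedly
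  homotopic to $ur$, and $d\iota\oplus 1$ is boundedly homotopic to $\xi\circ\iota$ through trivializations of
  $\iota^*TS\oplus\R$ with bounded inverse. Here $\xi$ is the framing of the tame metric $g$.
\end{lem}
\begin{proof}
  Let $\bar u\colon T'_4\to S$ be a bounded smooth approximation of $ur$. Consider the Lipschitz map
  $G=\xi^{-1}(0,1)\colon S\to S^m$. After a bounded number of subdivisions of $\Theta$, the map $Gu$ has a simplicial approximation
  with values in the $7$-skeleton of a fixed triangulation of $S^m$. So $Gu$, and hence $G\bar u$, is boundedly null-homotopic. Cut
  the null-homotopy into a bounded number of short steps, and lift each step to $\mathrm{SO}(m+1)$ by shortest rotations. This
  deforms $\xi\circ\bar u$ to a trivialization of the form $e\oplus 1$, where $e$ is an orthonormal frame of $\bar u^*TS$. We may
  take $e$ to be smooth and bounded.

  We first construct an immersion by corrugating $\bar u$. The map
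  \[
    \omega\colon\R^{15}\times I\to\C^{15}\times\R^{m-30},\quad
    (x,y)\mapsto\bigl((1+y_1)e^{ix_1},\ldots,(1+y_{15})e^{ix_{15}},y_{16},\ldots,y_{m-15}\bigr)
  \]
  is a periodic immersion. After composing it with a reflection if necessary, it preserves orientations. For small $\eta>0$ define
  \[
    \iota(x,y)=\exp_{\bar u(x)}\bigl(\eta\,e(x)\,\omega(\eta^{-2}\jmath(x),y)\bigr),\qquad(x,y)\in T'_4\times I.
  \]
  Multiply the $x$-derivatives of $\iota$ by $\eta$, divide the $y$-derivatives by $\eta$, and transport them to $\bar u(x)$. The
  result is $e(x)\,d\omega(\eta^{-2}\jmath(x),y)+O(\eta)$. We fix $\eta$ so small that the error is negligible. Then $\iota$ is a
  bounded immersion with bounded inverse differential. Contracting the argument of $d\omega$ to the origin and using that
  $\mathrm{GL}_m^+(\R)$ is connected, we see that $d\iota$ is boundedly homotopic to $e$. So $\iota$ has all the required properties
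  except injectivity. These properties survive bounded $C^1$-small perturbations and bounded rescalings of $y$.

  Cover $T'_3$ with bounded multiplicity by balls $P$ of a fixed small radius. We choose it so small that $\iota$ is boundedly
  bi-Lipschitz on the product of the doubled ball $2P$ with a small cube in $I$, and remains so after $C^1$-small perturbations. By
  the assumption on $u$, each unit ball of $S$ meets a bounded number of the sets $\iota(2P\times I)$. So we can divide the balls
  into a bounded number of classes, such that these sets have mutual distance at least $1$ within each class.

  We treat the classes one after another. For $P$ in the $l$-th class, we work in normal coordinates and add to $\iota$ a vector
  $v_P$ of length at most $\eta_l$, multiplied by a bump function of $x$ which equals $1$ on $P$ and is supported in $2P$. We
  require that afterwards $\iota(P\times 0)$ has distance at least $\delta_l$ from $\iota((T'_3-2P)\times 0)$. The vectors $v_P$
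  which violate this lie in an $O(\delta_l)$-neighbourhood of a boundedly Lipschitz image of a bounded number of $30$-dimensional
  balls. This neighbourhood has volume $O(\delta_l^{m-30})$. Since $m\geq 31$, a suitable $v_P$ exists if $\delta_l$ is small in
  terms of $\eta_l$. We choose $\eta_1\gg\delta_1\gg\eta_2\gg\cdots$, so that the total perturbation is $C^1$-small and later steps
  preserve half of each separation $\delta_l$.

  In the end, two points of $T'_3\times 0$ either lie in a common ball $2P$, or the distance of their images has a positive lower
  bound depending only on $m$, $d'$ and $M$. Hence $\iota$ is injective on the product of $T'_3$ with a cube whose size has such a
  lower bound. Rescaling $y$ finishes the proof.
\end{proof}

\subsection{The new metric}

\begin{proof}[Proof of lemma \ref{lem:inflation}]
  We identify $T_3$ with its image under $\iota$. Let $f$ be the inclusion of $\Theta$, and let $U=T_1$. Choose smooth functions
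  $\psi,\chi\colon S\to[0,1]$ whose derivatives with respect to $g_T$ have universal bounds, such that $\psi$ equals $1$ on $\Theta$
  and is supported in $T_{1/2}$, while $\chi$ equals $1$ on $T_1$ and is supported in $T_2$. For $0<\delta<1$ put
  \[
    g''=\chi g_T+(1-\chi)g,\qquad h=(\psi+\delta)^{-2}g''.
  \]
  The metric $g''$ is boundedly equivalent to $g$, with bounded derivatives.

  We evaluate the two homotopies of lemma \ref{lem:embedding} at a parameter given by $\chi$. The first one yields a map $\pi$ which
  equals $ur$ on $T_1$ and the identity outside $T_2$. It has bounded Lipschitz constant with respect to $g$ and satisfies (I4). The
  second one yields a framing with bounded derivative which is the standard one on $T_1$ and equals $\xi$ outside $T_2$. We
  orthonormalize it with respect to $h$.

  We claim that for small $\delta$, the metric $h$ satisfies the hypotheses of lemma \ref{lem:smoothing} with a universal $K$. On
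  $T_1$ we have $h=(\psi+\delta)^{-2}g_T$. There the sectional curvatures are at most
  $2(\psi+\delta)|\nabla^2\psi|+|\nabla\psi|^2$ in absolute value, and the covariant derivative of the framing is at most a
  universal multiple of $|\nabla\psi|$. Outside the support of $\psi$ we have $h=\delta^{-2}g''$, so both quantities tend to zero
  with $\delta$. For the volume, let $x\in T_{3/4}$. There is a small universal $c$ such that the flat ball of radius
  $c(\psi(x)+\delta)$ around $x$ lies in $T_1$, and $\psi+\delta$ varies on it by a factor of at most $2$. This ball lies in the
  unit ball for $h$, and its $h$-volume has a universal lower bound. For all other $x$, the unit ball for $h$ misses the support of
  $\psi$ and is almost Euclidean if $\delta$ is small. This proves the claim.

  Let $g'$ be the tame metric given by lemma \ref{lem:smoothing}. It is universally bi-Lipschitz equivalent to $h$. Since
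  $h\leq g_T$ along $\Theta$ and $h\geq\frac 14g_T$ on $U$, the maps $f$ and $r$ have a universal local Lipschitz constant $L$. A
  path from $\Theta$ to $S-U$ has $h$-length at least $\rho/(2\delta)$, so (I2) holds for small $\delta$. Outside the support of
  $\psi$, the local Lipschitz constant of $\pi\colon(S,g')\to(S,g)$ is a bounded multiple of $\delta$, so (I3) holds for small
  $\delta$. All conditions on $\delta$ depend only on $m$, $d'$ and $M$. Once $\delta$ is fixed, $h$ has bounded derivatives with
  respect to $g$, and (I1) follows from lemma \ref{lem:smoothing}.
\end{proof}

\section{A linear representation of the orbifold group}

\label{app:linear}

The bending argument in the following proof is due to Shalen \cite{Sh}.

\begin{proof}[Proof of lemma \ref{lem:linear}]
  Let $H_0$ be the free group on the $2d$ letters, and let $B=\Z/2*\Z/3$ be the group of one orbifold disk. Attaching the disks one
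  at a time, we obtain $H$ through a finite sequence of amalgams $H_{i+1}=H_i*_{\langle\gamma_i\rangle}B$. Here $\gamma_i\in H_0$ is
  one of the attaching words, identified with the boundary element of $B$. All these groups are word-hyperbolic, since they act
  properly and cocompactly on CAT($-1$) spaces. The subgroup $\langle\gamma_i\rangle$ is malnormal in $H_0$, where it is a free
  factor, and in $B\cong\mathrm{PSL}_2(\Z)$, where it is the stabilizer of a cusp. The action on the Bass--Serre tree then shows that
  $H_i$ is malnormal in $H_{i+1}$. Hence $\langle\gamma_i\rangle$ is malnormal in $H_i$.

  We embed the $H_i$ into $\PGL_2(\C)$ by induction. For $H_0$ we send the letters to matrices with algebraically independent
  entries. Then $\mathrm{tr}^2/\det$ takes a transcendental value on each $\gamma_i$. Hyperbolic structures on the orbifold disk
  give faithful representations of $B$ in which this invariant of the boundary element is any real number greater than $4$.
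  Applying a field automorphism of $\C$, we can realize any transcendental value. So, given an embedding of $H_i$, we may assume
  after conjugation that $H_i$ and $B$ are subgroups of $\PGL_2(\C)$ in which $\gamma_i$ is the same diagonal matrix.

  If an element of $H_i$ or of $B$ is triangular, then together with $\gamma_i$ it generates a solvable group. By hyperbolicity this
  group is virtually cyclic, and by malnormality it equals $\langle\gamma_i\rangle$. Thus all elements outside
  $\langle\gamma_i\rangle$ have two non-zero off-diagonal entries. Now conjugate $B$ by $\mathrm{diag}(t,1)$, where $t$ is
  transcendental over the field generated by all matrix entries. An element of $H_{i+1}$ which is not conjugate into a factor is
  conjugate to a product $a_1b_1\cdots a_kb_k$ with $a_l\in H_i-\langle\gamma_i\rangle$ and $b_l\in B-\langle\gamma_i\rangle$. Its
  image is a Laurent polynomial in $t$, in which the coefficient of $t^k$ is
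  \[
    \prod_{l=1}^k(b_l)_{12}\cdot\prod_{l=2}^k(a_l)_{21}\cdot a_1\begin{pmatrix}0&1\\0&0\end{pmatrix}.
  \]
  This matrix has rank one, so the image is not scalar. Hence $H_{i+1}$ embeds into $\PGL_2(\C)$.

  The adjoint representation $\PGL_2(\C)\to\SL_3(\C)$ is faithful, and every matrix in its image has the eigenvalue $1$. Finally we
  use Cassels' embedding theorem \cite{Ca}: given a finitely generated field of characteristic zero and finitely many non-zero
  elements of it, there are infinitely many $p$ for which the field embeds into $\Q_p$ in such a way that these elements become
  $p$-adic units. We apply it to the non-zero matrix entries of a finite generating set of $H\subset\SL_3(\C)$.
\end{proof}

\end{document}
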